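\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Hc}{\dot H^{\sigma_c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Point NLS at critical regularity]{The scattering region of the $L^2$ supercritical point NLS at critical regularity}
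\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Schr\"odinger equation on the line with a focusing power nonlinearity supported at one point, for every $L^2$ supercritical power. Adami, Fukuizumi and Holmer proved scattering for $H^1$ data below the ground state. We treat all data in the scale-invariant Sobolev space, where neither mass nor energy is defined, and we assume no bound on the solution. A solution either scatters, or splits into one standing wave and a free wave, or blows up in finite time with diverging critical norm. The data of the second kind form a topological hypersurface, which is exactly the boundary of the scattering region. In particular, the critical norm of the ground state is the sharp scattering threshold.
\end{abstract}

\maketitle

\section{Introduction}

A thin nonlinear layer inside a linear medium can be modeled by placing the nonlinearity at a single point \cite{MB}. This leads to the equation
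\begin{equation}\label{E:NLS}
i\partial_t\psi+\partial_x^2\psi+\delta(x)|\psi|^{p-1}\psi=0,\qquad \psi(x,0)=\psi_0(x),\qquad x\in\R .
\end{equation}
Thus $\psi$ is a free wave away from the origin, where $\partial_x\psi$ jumps by $-|\psi|^{p-1}\psi$. We assume $p>3$ throughout. The problem is locally well-posed in $H^1$ \cite{AT,HL}, and $H^1$ solutions conserve
\[
M(\psi)=\int|\psi|^2,\qquad E(\psi)=\frac12\int|\partial_x\psi|^2-\frac1{p+1}|\psi(0)|^{p+1}.
\]
The standing waves are $e^{i\omega t+i\theta}\varphi^\omega$, where $\varphi^\omega=(2\sqrt\omega)^{\frac1{p-1}}e^{-\sqrt\omega|x|}$ and $\omega>0$. We write $\varphi_0=\varphi^1$ for the ground state.

Scattering below the ground state was proved by Adami, Fukuizumi and Holmer \cite{AFH}; see Theorem \ref{T:known}. Ardila \cite{A} extended it to $H^1$ solutions for which $\sup_t|\psi(0,t)|^{p+1}M(\psi)^{(1-\sigma_c)/\sigma_c}$ is below its value at the ground state, with $\sigma_c$ as defined below. He also obtained results at the threshold, and above it for some data of finite variance. At critical regularity, Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved scattering for the defocusing cubic equation, whose critical norm is the conserved mass. For the standard NLS with a non-conserved critical norm, scattering is usually proved under the hypothesis that this norm stays bounded, as in \cite{KM,Mu}. For the radial cubic NLS in dimension three, Nakanishi and Schlag \cite{NS} described the boundary of the scattering region at energies slightly above that of the ground state.

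\medskip
{\bf Notation.} We put $F(z)=|z|^{p-1}z$ and write $F'$ for its real differential. A dot denotes a time derivative, $D=-i\partial_t$, and $b(D)$ is the Fourier multiplier in time with symbol $b(\tau)$. The \emph{spectrum} of a function is the support of its Fourier transform. The projection onto $\tau<0$ is $P_-$, and $\one_+=\one_{(0,\infty)}$. Finally $\la f,g\ra=\Re\int f\bar g\,dt$ and $\la t\ra=(1+t^2)^{1/2}$.
\medskip

The scaling $\psi\mapsto\lambda^{\frac1{p-1}}\psi(\lambda x,\lambda^2t)$ preserves \eqref{E:NLS} and the norm of $\Hc$. The relevant exponents are
\[
\sigma_c=\frac12-\frac1{p-1},\qquad q=2(p-1)>4,\qquad \tilde q=\frac qp\in\Big(\frac43,2\Big).
\]
We first recall the known dichotomy.

\begin{theorem}[\cite{HL,AFH}]\label{T:known}
Let $\psi_0\in H^1$ and $M(\psi_0)^{\frac{1-\sigma_c}{\sigma_c}}E(\psi_0)<M(\varphi_0)^{\frac{1-\sigma_c}{\sigma_c}}E(\varphi_0)$. If the quantity $\|\psi_0\|_{L^2}^{(1-\sigma_c)/\sigma_c}\|\partial_x\psi_0\|_{L^2}$ is smaller than its value at $\varphi_0$, the solution is global and scatters in $H^1$. If it is larger, the solution blows up in finite time.
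\end{theorem}

Every $\psi_0\in\Hc$ generates a unique maximal solution $\psi\in C([0,T_+);\Hc)$ with $\psi(0,\cdot)\in L^q_\loc([0,T_+))$; see Section \ref{S:local}. Our main result describes all of these solutions. We state it for positive times.

\begin{theorem}[asymptotic completeness]\label{T:main}
Let $p>3$ and $\psi_0\in\Hc$. Exactly one of the following holds.
\begin{itemize}
\item[(S)] $T_+=\infty$, and there is $\psi^+\in\Hc$ such that $\|\psi(t)-e^{it\partial_x^2}\psi^+\|_{\Hc}\to0$ as $t\to\infty$.
\item[(T)] $T_+=\infty$, and there are $\psi^+\in\Hc$, $\omega>0$ and a real function $\theta$ such that
\[
\lim_{t\to\infty}\|\psi(t)-e^{i\theta(t)}\varphi^\omega-e^{it\partial_x^2}\psi^+\|_{\Hc}=0 .
\]
\item[(B)] $T_+<\infty$, and $\|\psi(t)\|_{\Hc}\to\infty$ as $t\to T_+$.
\end{itemize}
\end{theorem}

Let $\cS,\cT,\cB\subset\Hc$ be the corresponding sets of data.

\begin{theorem}[the scattering threshold]\label{T:boundary}
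Let $p>3$. The sets $\cS$ and $\cB$ are open, and $T_+:\Hc\to(0,\infty]$ is continuous. The set $\cT$ is a closed topological submanifold of real codimension one, and $\cT=\partial\cS=\partial\cB$.
\end{theorem}

In case (T), $\|\psi(t)\|^2_{\Hc}$ tends to $\|\varphi_0\|_{\Hc}^2+\|\psi^+\|_{\Hc}^2$, because free waves tend weakly to zero. Hence every global solution is bounded in $\Hc$, and we have the following criterion. The standing waves show that its constant is optimal.

\begin{corollary}
If $\liminf_{t\to T_+}\|\psi(t)\|_{\Hc}<\|\varphi_0\|_{\Hc}$, then $\psi$ is global and scatters.
\end{corollary}

Theorem \ref{T:main} contains the scattering theorems of \cite{AFH,A}. Their hypotheses bound the $H^1$ norm and exclude (T) by weak lower semicontinuity, and \cite[Proposition 2.4]{AFH} then gives convergence in $H^1$. The space $\Hc$ cannot be enlarged much. The data $a|x|^{-1/(p-1)}$ miss it only by a logarithm, and for suitable $a$ the equation \eqref{E:charge} below has a solution $bt^{-1/q}$, which neither lies in $L^q(1,\infty)$ nor approaches a standing wave. We make no claim for $p\le3$, nor about the smoothness of $\cT$.

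Since no conservation law is available, we work with the trace $\psi(0,t)$ and obtain bounds by rescaling. We classify the limits of rescaled traces. We then show that a standing wave cannot be created when the incoming wave is negligible at its scale, and that a solution which leaves it must scatter.

Several ideas come from earlier work. The derivation of bounds from a Liouville theorem follows Pol\'a\v cik, Quittner and Souplet \cite{PQS}. The study of limit trajectories through their time spectrum is due to Komech and Komech \cite{KK}. They treat the Klein--Gordon equation, where that spectrum is bounded and the Titchmarsh theorem applies. Here it fills a half-line, and we use analytic continuation instead. Related complex analysis appears in \cite{CCLR} for a linear time-periodic point potential. The spectrum of the linearization at a standing wave was computed in \cite{BKKS}. The proof that the critical norm diverges is modeled on \cite{ESS,MR}.

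Section \ref{S:local} contains the local theory and two scattering criteria. Section \ref{S:near} gives estimates near the standing waves. Sections \ref{S:entire} and \ref{S:profiles} study the limits of rescaled solutions, and the theorems are proved in Section \ref{S:proofs}.

\section{Local theory, scattering criteria, and compactness}\label{S:local}

We understand \eqref{E:NLS} as the Duhamel formula
\begin{equation}\label{E:Duhamel}
\psi(t)=e^{it\partial_x^2}\psi_0+i\int_0^te^{i(t-t')\partial_x^2}\delta\,F(u(t'))\,dt',
\end{equation}
where the trace $u=\psi(0,\cdot)$ solves
\begin{equation}\label{E:charge}
u=h+\cL(\one_+F(u)),\qquad h(t)=[e^{it\partial_x^2}\psi_0](0),\qquad
\cL f(t)=\frac{e^{i\pi/4}}{2\sqrt\pi}\int_{-\infty}^t\frac{f(t')\,dt'}{\sqrt{t-t'}} .
\end{equation}
This formula extends $u$ by $h$ to negative times. We put $v=u-h$. Note that $h$ has spectrum in $(-\infty,0]$. By \cite[Proposition 2.1]{AFH} and Sobolev embedding,
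\begin{equation}\label{E:linear}
\begin{gathered}
\|h\|_{L^q}\lesssim\|h\|_{\dot H^{1/2-1/q}}\lesssim\|\psi_0\|_{\Hc},\\
\|\cL f\|_{L^q}+\Big\|\int e^{-it\partial_x^2}\delta f(t)\,dt\Big\|_{\Hc}\lesssim\|f\|_{\dot H^{-1/q}}\lesssim\|f\|_{L^{\tilde q}} .
\end{gathered}
\end{equation}
The same holds with $(\sigma_c,q,\tilde q)$ replaced by $(0,4,\frac43)$. Multiplication by the indicator of an interval is uniformly bounded on $\dot H^a$ and on $H^a$ for $|a|<\frac12$; see \cite[Lemma 2.2]{AFH}.

By the Hardy--Littlewood--Sobolev inequality, $\|\cL(Vw)\|_{L^r}\lesssim\|V\|_{L^2}\|w\|_{L^r}$ for $2<r<\infty$. We fix $\eta>0$ so small that $w\mapsto\cL(Vw)$ has norm at most $\frac12$ on $L^q$ and on $L^{4p}$ whenever $\|V\|_{L^2}\le p(2\eta)^{p-1}$. Contraction and subdivision, as in \cite[Propositions 2.3 and 2.5]{AFH}, give the following facts.
\begin{itemize}
\item[(L1)] For any $h\in L^q(0,\infty)$, \eqref{E:charge} has a unique maximal solution in $L^q_\loc([0,T_+))$. If $u\in L^q(0,T_+)$, then $T_+=\infty$. This is the case when $\|h\|_{L^q(0,\infty)}$ is small.
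\item[(L2)] If $T\le\infty$, $u\in L^q(0,T)$ and $h_n\to h$ in $L^q(0,T)$, then $u_n$ exists on $(0,T)$ for large $n$ and tends to $u$ in $L^q(0,T)$.
\item[(L3)] (S) holds if and only if $T_+=\infty$ and $u\in L^q(0,\infty)$.
\end{itemize}
For $\psi_0\in H^1$ the lifespan $T_+$ equals the $H^1$ lifespan. Indeed $h$ is then bounded, so $u\in L^{4p}_\loc$ by the choice of $\eta$, and $u\in L^\infty_\loc$ by \eqref{E:charge}. Conservation of energy then bounds the $H^1$ norm on compact subintervals of $[0,T_+)$.

The inverse of $\cL$ is the half derivative
\[
\cD w(t)=c_0\int_0^\infty\frac{w(t)-w(t-r)}{r^{3/2}}\,dr,\qquad c_0=\frac{e^{-i\pi/4}}{\sqrt\pi}.
\]
Its symbol $m(\tau)=2e^{-i\pi/4}(i\tau)^{1/2}$ equals $2\sqrt\tau$ for $\tau\ge0$ and $-2i\sqrt{|\tau|}$ for $\tau<0$. By duality, $\cD$ acts on locally integrable functions with $\int_{-\infty}^0\la t\ra^{-3/2}|w|<\infty$. It only involves the past. Equation \eqref{E:charge} gives
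\begin{equation}\label{E:D}
\cD u=F(u)+\cD h\quad\text{on }(0,T_+),\qquad \cD h\in\dot H^{-1/q}.
\end{equation}
The scaling acts by $u\mapsto\lambda^{1/q}u(\lambda t)$ and preserves the $L^q$ norm. For $u$ defined on $(-\infty,T)$ we define the \emph{local time scale}
\[
\ell(t)=\sup\{l\le T-t:\ \|u\|_{L^q(t-l,t+l)}\le\eta\}.
\]

Our first lemma replaces conservation of mass. For $T>0$ let
\[
\nu_T(\phi)=T^{1/q}\|\hat\phi\|_{L^1(|\xi|\le T^{-1/2})}+T^{-\sigma_c/2}\|\hat\phi\|_{L^2(|\xi|>T^{-1/2})}.
\]
This seminorm is invariant under the free flow. It satisfies $\nu_T(\phi)\lesssim\|\phi\|_{\Hc}$ and $\nu_T(\phi)\lesssim T^{-\sigma_c/2}\|\phi\|_{L^2}$. By density, if $\phi\in\Hc$, then $\nu_T(\phi)\to0$ both as $T\to0$ and as $T\to\infty$.

\begin{lemma}\label{L:avg}
Let $\psi$ satisfy the Duhamel formula on a compact interval $I$ of length $T$, with $F(u)\in L^{4/3}(I)$. Suppose $\psi(t_0)\in\Hc+L^2$ for some $t_0\in I$. Then
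\[
\Big|\int_{I'}u\,dt\Big|\lesssim T^{1-1/q}\,\nu_T(\psi(t_0))\qquad\text{for all intervals }I'\subset I .
\]
The same is true for free solutions.
\end{lemma}

\begin{proof}
We may take $T=1$ and $t_0=0$. Write $\nu=\nu_1(\psi(0))$. Let $\phi$ be the part of $\psi(0)$ with $|\xi|\le1$, and $h_0=[e^{it\partial_x^2}\phi](0)$. Then $\|h_0\|_{C^1}\lesssim\nu$. Take $\chi\in C_c^\infty(\R)$ equal to $1$ near $0$. The function $r=\psi-e^{it\partial_x^2}\phi+h_0(t)\chi(x)$ has trace $u$, satisfies $\|r(0)\|_{L^2}\lesssim\nu$, and solves
\[
i\partial_tr+\partial_x^2r+\delta F(u)=i\dot h_0\chi+h_0\chi''.
\]
We pair this equation with $r$ and with $|x|\chi(x)$. Both identities hold for a general source $\delta f$ with $f\in L^{4/3}$, by approximation and the $L^2$ version of \eqref{E:linear}. Since $\Im(F(u)\bar u)=0$, the first gives $\sup_I\|r(t)\|_{L^2}\lesssim\nu$. Since $(|x|\chi)''-2\delta\in C_c^\infty$ and $|x|\chi$ vanishes at $0$, the second gives
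\[
2u=-i\frac d{dt}\int r\,|x|\chi\,dx+O(\nu).
\]
Integrate over $I'$. For free solutions, replace $F$ by $0$.
\end{proof}

\begin{proposition}[first scattering criterion]\label{P:restart}
There is $\eta_0>0$ such that (S) holds if, for some $b\in(0,T_+)$,
\[
\|h\|_{L^q(b,\infty)}+\Big\|\frac1r\int_{b-r}^bv\,dt\Big\|_{L^q_r(0,\infty)}\le\eta_0 .
\]
\end{proposition}

\begin{proof}
For $t,\varrho>0$ we have $\int_0^\varrho\frac{dr}{(t+r)\sqrt{r(\varrho-r)}}=\frac{\pi}{\sqrt{t(t+\varrho)}}$. By Fubini's theorem,
\[
\cL(\one_{(0,b)}F(u))(b+t)=\frac1\pi\int_0^\infty\frac{t^{1/2}}{r^{1/2}(t+r)}\,v(b-r)\,dr .
\]
After an integration by parts, the right side is bounded by a constant times the same integral with $v(b-r)$ replaced by $|r^{-1}\int_{b-r}^bv|$. The kernel is homogeneous of degree $-1$, and $\int_0^\infty r^{-1/2-1/q}(1+r)^{-1}dr<\infty$. So it is bounded on $L^q(0,\infty)$. Now restart \eqref{E:charge} at time $b$ and use (L1) and (L3).
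\end{proof}

An \emph{entire solution} is a function $U\in C^3(\R)$, bounded with its first three derivatives, such that $\cD U=F(U)$ on $\R$.

\begin{lemma}[compactness]\label{L:compact}
Let $W$ be an open interval. Suppose that $\cD u_n=F(u_n)+g_n$ on each compact subset of $W$ for large $n$, and that $g_n\to0$ in $H^{-1/q}_\loc(W)$. Suppose that every $t\in W$ has a neighborhood $I$ such that, for large $n$, $\|u_n\|_{L^q(I)}\le\eta$ and $\int_{-\infty}^t\la t'\ra^{-3/2}|u_n|\,dt'\le C(t)$. Then $(u_n)$ is precompact in $L^q_\loc(W)$.

If $W=\R$ and $\|u_n\|_{L^q(I)}\le\eta$ for all intervals of a fixed length $c$, then every limit is an entire solution, with bounds depending only on $c$.
\end{lemma}

\begin{proof}
Shrink $I$ so that $I\Subset W$, and let $\chi\in C_c^\infty(I)$. On $I$,
\[
\chi u_n=\cL(\chi F(u_n))+\cL(\chi g_n)+\cL[\cD,\chi]u_n .
\]
The commutator vanishes to the left of $\supp\chi$. Its kernel is $O(\min(r^{-1/2},r^{-3/2}))$, so $[\cD,\chi]u_n$ is bounded in $L^\infty(I)$. Hence the last term is bounded in $C^{1/2}(I)$. The second term tends to $0$ in $L^q$ by \eqref{E:linear}. Along a subsequence we therefore have
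\[
\|\chi(u_n-u_l)\|_{L^q}\le\tfrac12\|\chi(u_n-u_l)\|_{L^q}+o(1),
\]
which proves compactness.

In the second case a limit $U$ solves $\cD U=F(U)$, and $\chi U-\cL(|U|^{p-1}\chi U)$ is bounded on $I$. The choice of $\eta$ gives $U\in L^{4p}$ locally uniformly. Then $F(U)\in L^4$ and $U\in C^{1/4}$ locally uniformly. The high frequency part of $\cD^{-1}$ gains half a derivative in H\"older spaces, and $F\in C^3$. Iteration finishes the proof.
\end{proof}

\begin{proposition}[second scattering criterion]\label{P:typeI}
\begin{itemize}
\item[(1)] If $T_+=\infty$ and $\ell(t)\gtrsim t$ for $t\ge1$, then (S) holds.
\item[(2)] If $T_+<\infty$ and $\ell(t)\gtrsim T_+-t$ for $t$ near $T_+$, then (B) holds.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Let $I_k=(2^k,2^{k+1})$. The numbers $a_k=\|u\|_{L^q(I_k)}$, $k\ge0$, are bounded. The functions $T^{1/q}u(Tt)$, $T\to\infty$, satisfy the hypotheses of Lemma \ref{L:compact} on $(0,\infty)$. Indeed, their tails are controlled by summing over dyadic intervals, and the rescalings of $\cD h$ tend to zero away from $t=0$ by the density of $C_c^\infty$ in $\dot H^{-1/q}$. By Lemma \ref{L:avg} every limit is zero. Hence $a_k\to0$. By \eqref{E:linear} and H\"older's inequality,
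\begin{equation}\label{E:dyadic}
a_k\le b_k+C\sum_{l\le k}2^{-c(k-l)}a_l^p,\qquad (b_k)\in\ell^q,
\end{equation}
with $c=\frac12-\frac1q$. Since $a_k\to0$, this gives $(a_k)\in\ell^q$.

(2) Now let $I_k=(T_+-2^{-k},T_+-2^{-k-1})$, for large $k$. Again $(a_k)$ is bounded. As $\tilde q>\frac43$, it follows that $F(u)\in L^{4/3}(0,T_+)$. So $e^{-it\partial_x^2}\psi(t)-\psi_0$ converges in $L^2$, and $\psi$ extends to $t=T_+$. If (B) fails, then $\psi(T_+)\in\Hc$ by weak compactness. Apply Lemma \ref{L:avg} with $t_0=T_+$, and Lemma \ref{L:compact} on $(-\infty,0)$. They show that $T^{1/q}u(T_++Tt)\to0$ in $L^q_\loc(-\infty,0)$ as $T\to0$. Hence $a_k\to0$. Estimate \eqref{E:dyadic} holds with $c=\frac1q$, so $u\in L^q(0,T_+)$. This contradicts (L1).
\end{proof}

\section{Estimates near the standing waves}\label{S:near}

From now on a \emph{standing wave} is a trace $S=Ae^{i\omega t+i\theta}$ with $A^{p-1}=2\sqrt\omega>0$. We call $A$ its amplitude. The set of standing waves with $\omega\in\Omega$ is denoted $\Sigma_\Omega$. For $j\in\Z$ put $\|w\|_j=\|w\|_{L^q(j-1,j+1)}$. If $b$ is a smooth symbol of order $0$, the Mikhlin theorem and the decay of the kernel give, for all $N$,
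\begin{equation}\label{E:mult}
\|b(D)w\|_j\lesssim\sum_l\la j-l\ra^{-N}\|w\|_l .
\end{equation}
If $b$ has order $-\frac12$, we may use $\|w\|_{L^{\tilde q}(l-1,l+1)}$ on the right. We use two kernels on $\Z$:
\[
k_j=\la j\ra^{-11},\qquad K_j=\la j\ra^{-3/2}\ \ (j>0),\qquad K_j=\la j\ra^{-10}\ \ (j\le0).
\]
They satisfy $k\le K$ and $K*K\lesssim K$.

Fix compact intervals $\Omega_0$ and $\Omega\subset(0,\infty)$, with $\Omega_0$ in the interior of $\Omega$. For any $u$ with $\sup_j\|u\|_j<\infty$ define
\[
d_j=\min_{S\in\Sigma_\Omega}\|u-S\|_j,\qquad \gamma_j=\|\la D\ra^{-1/2}(\cD u-F(u))\|_j,\qquad \rho=k*(\gamma+d^2).
\]
Let $S_j$ be a minimizer. The three sequences are bounded. In the next lemma the constants may depend on $\Omega_0$, $\Omega$ and $\sup_j\|u\|_j$.

\begin{lemma}\label{L:mod}
Let $b$ be a smooth symbol of order $0$.
\begin{itemize}
\item[(a)] If $b=0$ on $\Omega$, then $\|b(D)u\|_j\lesssim(k*d)_j$.
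\item[(b)] If $\supp b$ is disjoint from $[0,2\max\Omega]$, then $\|b(D)u\|_j\lesssim\rho_j$.
\item[(c)] There is $\eps_*>0$ with the following property. Let $J\subset\Z$ be an interval on which $\min_{S\in\Sigma_{\Omega_0}}\|u-S\|_j\le\eps_*$. Then
\[
d_j\lesssim\Gamma_j:=\sum_lK_{j-l}\big(\gamma_l+\one_{l\notin J}\|u\|_l\big)\qquad(j\in J).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Two elements of $\Sigma_\Omega$ at distance $\eps$ in $L^q(0,1)$ have frequencies and phases within $O(\eps)$. So they differ by $O(\eps\la t\ra)$ at time $t$. Comparing consecutive minimizers gives
\begin{equation}\label{E:chain}
\|u-S_j\|_l\lesssim\la l-j\ra\sum_{\min(j,l)\le i\le\max(j,l)}d_i .
\end{equation}
Together with \eqref{E:mult} and $b(D)S_j=0$, this proves (a).

\emph{The linearized equation.} Take $j=0$. After a bounded rescaling and a change of phase, $S_0=Ae^{it}$. Write $e^{-it}(u-S_0)=w=w_1+iw_2$ and
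\[
R=e^{-it}\big[\cD u-F(u)\big]+e^{-it}\big[F(u)-F(S_0)-F'(S_0)(u-S_0)\big].
\]
Then $\frac12m(1+D)w-w-(p-1)w_1=\frac12R$. Put $n=\frac12m(1+\tau)$, $n^*=\frac12\overline{m(1-\bar\tau)}$ and $\varsigma=n+n^*$. From $n^2=1+\tau$ and $n^{*2}=1-\tau$ we obtain $n-n^*=2\tau/\varsigma$ and $4\tau^2=\varsigma^2(4-\varsigma^2)$. Hence
\begin{equation}\label{E:M}
\mathbf M(D)\binom{w_1}{w_2}=\frac12\binom{\Re R}{\Im R},\qquad
\mathbf M=\begin{pmatrix}\varsigma/2-p& i\tau/\varsigma\\ -i\tau/\varsigma&\varsigma/2-1\end{pmatrix},
\end{equation}
and $\det\mathbf M=(\varsigma/2-1)(\varsigma+1-p)$. For $|\tau|\le1$ we have $\varsigma\in[\sqrt2,2]$, and $\varsigma=2$ only at $\tau=0$. For real $|\tau|>1$ the number $\varsigma$ is not real. Since $p>3$, the only real zero of $\det\mathbf M$ is a double zero at $\tau=0$. The matrix $\mathbf M$ is smooth away from $\pm1$, and $\mathbf M^{-1}$ has order $-\frac12$ at infinity.

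The second bracket in $R$ is $O(\|u-S_0\|_l^2)$ in $L^{\tilde q}(l-1,l+1)$. By \eqref{E:mult} and \eqref{E:chain}, every smooth multiplier of order $-\frac12$ therefore maps $\Re R$ and $\Im R$ to functions with $\|\cdot\|_0\lesssim\rho_0$. In case (b) the symbol $b(1+\tau)\mathbf M(\tau)^{-1}$ is smooth. This proves (b).

\emph{Proof of (c).} Let $0\in J$. Let $\varpi$ be a real even cutoff with small support, equal to $1$ near $0$. The tangent space to the standing waves at $S_0$ is $\{\dot w_1=0,\ \dot w_2=qw_1\}$. Both $\varsigma-2$ and $\varsigma/2-p+q/\varsigma$ are $O(\tau^2)$. So by Cramer's rule, $\varpi(D)\dot w_1$ and $\varpi(D)(\dot w_2-qw_1)$ are smooth multipliers applied to $\Re R$ and $\Im R$. Thus $\varpi(D)w$ is within $O(\rho_0)$ of the tangent space in the norm $\|\cdot\|_0$.

To estimate $(1-\varpi(D))w$ we must remove the singularities at $\pm1$. For small $\mu>0$, replace $m$ by $m(\tau)(1-\varpi(\tau/\mu))$. This changes $\mathbf M$ into a smooth matrix $\mathbf M_\mu$, which differs from $\mathbf M$ only near $\pm1$, and there by $O(\mu^{1/2})$. It also adds to $R$ the term $-e^{-it}\cD\varpi(D/\mu)u$. The old terms of $R$ contribute at most $C_\mu\rho_0$.

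For the new term we may cut $\mathbf M_\mu^{-1}$ off to fixed neighborhoods of $\pm1$. There its derivatives of order $i=1,2$ are $O(|\tau\mp1|^{1/2-i})$, uniformly in $\mu$. So its kernel is bounded both by $C\la t\ra^{-3/2}$ and by $C_\mu\la t\ra^{-11}$. The kernel of $\cD\varpi(D/\mu)$ is $\mu^{3/2}(\cD\check\varpi)(\mu t)$. The function $\cD\check\varpi$ is $O(t^{-3/2})$ at $+\infty$ and decays rapidly at $-\infty$. Let $P_0$ be a fixed smooth low frequency cutoff, equal to $1$ near $0$ and to $0$ on $\Omega$. The new term then contributes at most $\sum_lK^\mu_{-l}\|P_0u\|_l$, where
\[
0\le K^\mu\le C_\mu K,\qquad \|K^\mu\|_{\ell^1}\le C\mu^{1/2}.
\]

Hence $w$ is within $Y=C_\mu\rho_0+\sum_lK^\mu_{-l}\|P_0u\|_l$ of a tangent vector. If $Y\le d_0$, this vector has size $O(d_0)$. Moving $S_0$ along it keeps us in $\Sigma_\Omega$ when $\eps_*$ is small, and gives $d_0\lesssim Y+d_0^2$. Since $d_0^2\le\rho_0$, in all cases we obtain
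\[
d_j\le C_\mu\rho_j+C\sum_lK^\mu_{j-l}\|P_0u\|_l\qquad(j\in J).
\]

Put $x=\one_Jd$. An integer $l\notin J$ adjacent to $J$ has $\|u\|_l\gtrsim1$. Consequently $k*\one_{J^c}\lesssim\Gamma$ on $J$, and $k*\one_J\lesssim\Gamma$ on $J^c$. Using (a) on $J$ and \eqref{E:mult} on $J^c$, we find $\|P_0u\|_l\lesssim(k*x)_l+\Gamma_l$ for all $l$. Therefore
\[
x\le K'*x+C_\mu\Gamma,\qquad K'=C_\mu\eps_*k+CK^\mu*k .
\]
Choose $\mu$, and then $\eps_*$, so that $\|K'\|_{\ell^1}\le\frac12$. If $r$ integers have sum $j$, one of them has the sign of $j$ and modulus at least $|j|/r$. So the $r$-fold convolution of $K'$ is at most $Cr^{11}2^{-r}K$. Iterating the last inequality proves (c).
\end{proof}

The next identity replaces conservation of energy. Given $a\le b$ and $L\ge1$, let $\chi$ be a smooth function equal to $1$ on $[a,b]$ and supported in $[a-L,b+L]$. We take its two transitions to be rescalings of a fixed monotone one. Put $c_p=\frac14-\frac1{p+1}>0$.

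\begin{lemma}\label{L:Poh}
Let $z$ be bounded with two bounded derivatives, and $e=\cD z-F(z)$. Then, uniformly in $a$ and $b$,
\[
2\|P_-(\chi z)\|^2_{\dot H^{3/4}}=c_p\int(\chi^2)'|z|^{p+1}dt+\big\la e,\chi^2\dot z+\tfrac12\chi\chi'z\big\ra+O(L^{-1/2}\|z\|_{L^\infty}^2).
\]
\end{lemma}

\begin{proof}
By Plancherel's theorem, the left side is $\la\cD(\chi z),\partial_t(\chi z)\ra$. Put $\Theta=\chi(t-r)-\chi(t)+r\chi'(t)$. Differentiating the commutator and integrating by parts in $r$ gives
\[
\partial_t[\cD,\chi]z=\frac12\chi'\cD z+\frac32c_0\int_0^\infty\Theta\,r^{-5/2}z(t-r)\,dr .
\]
Since $\int|\Theta|\,dt\lesssim\min(r^2/L,r)$, the last term is $O(L^{-1/2}\|z\|_{L^\infty})$ in $L^1$. So, up to the stated error, the left side equals $\la\cD z,\chi^2\dot z+\frac12\chi\chi'z\ra$. Substitute $\cD z=F(z)+e$ and use $\Re(F(z)\dot{\bar z})=\partial_t|z|^{p+1}/(p+1)$.
\end{proof}

\section{Entire solutions}\label{S:entire}

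\begin{proposition}[rigidity]\label{P:rigid}
A nonzero entire solution $U$ with spectrum in $[0,\infty)$ is a standing wave.
\end{proposition}

\begin{proof}
The function $U$ extends to a bounded holomorphic function on the upper half-plane $\C_+$, continuous up to $\R$, with $|U'(\zeta)|\lesssim\min(1,1/\Im\zeta)$. Rotating the ray of integration in $\cD$ shows that $f=F(U)$ has a bounded holomorphic extension as well, namely
\begin{equation}\label{E:half}
f(z)=\frac1{\sqrt\pi}\int_0^\infty\frac{U(z)-U(z+iy)}{y^{3/2}}\,dy=-\frac2{\sqrt\pi}\int_z^{i\infty}\frac{U'(\zeta)\,d\zeta}{\sqrt{-i(\zeta-z)}} .
\end{equation}
The path may be any polygonal path along which $\Im\zeta$ increases and which is eventually vertical. Put $V=f/U$ and $\beta=2/(p-1)$. On $\R$ we have $U\ne0$ almost everywhere, and $V^\beta=|U|^2$ at such points.

\emph{Step 1: $U$ is an entire function.} Consider the rhombus with vertices $\pm X$ and $\pm iY$. We can choose $X$ and $Y$ arbitrarily large so that $Uf$ has no zero on the two closed upper sides. Let $\Gamma_\pm$ be the path from $-iY$ through $\pm X$ and $iY$ to $i\infty$. By reflection, the formulas
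\[
U_\pm(\zeta)=\overline{V(\bar\zeta)^\beta/U(\bar\zeta)},\qquad f_\pm(\zeta)=\overline{V(\bar\zeta)}\,U_\pm(\zeta)
\]
continue $U$ and $f$ holomorphically along the lower part of $\Gamma_\pm$. Here the branch of $V^\beta$ is positive on the real axis near $\pm X$. The two continuations differ only by this choice of branch. So near $-iY$ we have $(U_+,f_+)=c\,(U_-,f_-)$ for a constant $c$.

The last formula in \eqref{E:half} persists under continuation along $\Gamma_\pm$. Use it at $z=-i(Y+y)$ for small $y>0$, and subtract. The segments from $z$ to $-iY$ cancel, and we obtain
\[
\int_{\Gamma_+}\frac{U_+'(\zeta)\,d\zeta}{\sqrt{y+Y-i\zeta}}=c\int_{\Gamma_-}\frac{U_-'(\zeta)\,d\zeta}{\sqrt{y+Y-i\zeta}} .
\]
By analyticity this holds for all $y>0$. Insert $w^{-1/2}=\pi^{-1/2}\int_0^\infty e^{-\lambda w}\lambda^{-1/2}d\lambda$, use the injectivity of the Laplace transform, and integrate by parts. This gives
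\begin{equation}\label{E:loop}
\int_{\Gamma_+}U_+e^{i\lambda\zeta}d\zeta=c\int_{\Gamma_-}U_-e^{i\lambda\zeta}d\zeta\qquad(\lambda>0).
\end{equation}

Suppose $c\ne1$. Then \eqref{E:loop} shows that $\Phi(\lambda)=\int_0^{i\infty}Ue^{i\lambda\zeta}d\zeta$ extends to an entire function. By Cauchy's theorem, $\Phi(\lambda)=\int_0^{\pm\infty}Ue^{i\lambda t}dt$ for $\pm\Im\lambda>0$. So the Fourier transform of $U$ is the jump of $\Phi$ across $\R$, which is zero. This is a contradiction.

Hence $c=1$. The continuation of $U$ is single valued near the boundary of the rhombus, and by \eqref{E:loop} it is orthogonal there to all polynomials. Its Cauchy integral therefore extends it holomorphically to the inside. As $X$ and $Y$ are arbitrarily large, $U$ is entire. By \eqref{E:half}, so is $f$.

\emph{Step 2: $V$ is constant.} Let $U^*(z)=\overline{U(\bar z)}$. The identity $\beta V'/V=(UU^*)'/(UU^*)$ holds on a real interval, hence everywhere. Its residues are nonnegative, so $V$ has no poles.

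We use the canonical factorization of bounded holomorphic functions in $\C_+$; see \cite{K}. Since $U$ and $f$ are holomorphic across $\R$, it reads $U=e^{ia_1z}B_1O_1$ and $f=e^{ia_2z}B_2O_2$. Here the $B_i$ are Blaschke products, the $O_i$ are outer, and $a_i\ge0$. As $V$ has no poles, $B_1$ divides $B_2$. The quotient $O_2/O_1$ is outer with bounded boundary modulus $|U|^{p-1}$, so it is bounded. Finally $|U(z)|\lesssim e^{-a_1\Im z}$, and by \eqref{E:half} the function $f$ obeys the same bound for $\Im z\ge1$. Hence $a_2\ge a_1$.

Thus $V$ is bounded in $\C_+$. Being real on $\R$, it is bounded in $\C$, and so it is constant. Then $UU^*$ is a nonzero constant, so $B_1$ and $O_1$ are constant. Hence $U$ is a multiple of $e^{ia_1t}$, and the equation makes it a standing wave.
\end{proof}

We call an entire solution $U$ \emph{decaying} if it has the following three properties:
\begin{itemize}
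\item $\|U-S\|_j\to0$ as $j\to-\infty$, for some standing wave $S$;
\item $U(t)\to0$ as $t\to+\infty$;
\item $|\int_IU\,dt|\le C|I|^{3/4}$ for all intervals $I$.
\end{itemize}

\begin{proposition}[classification]\label{P:class}
An entire solution is zero, a standing wave, or decaying.
\end{proposition}

\begin{proof}
By Lemma \ref{L:Poh} with $e=0$ and $L=1$, the norm $\|P_-(\chi U)\|_{\dot H^{3/4}}$ is bounded independently of $a$ and $b$. So for each $\varpi\in C_c^\infty(-\infty,0)$ the function $\varpi(D)U$ is in $L^2$, and it tends to zero at $\pm\infty$. Every limit of translates $U(t_n+\cdot)$ with $|t_n|\to\infty$ is thus an entire solution with spectrum in $[0,\infty)$. By Proposition \ref{P:rigid} it has constant modulus.

Suppose $a_n<b_n$ give limits of moduli $A$ and $B$. Let $n\to\infty$ and then $L\to\infty$ in Lemma \ref{L:Poh}. We obtain $A\ge B$. By interlacing sequences, $|U(t)|$ has limits $A_\pm$ at $\pm\infty$, and $A_-\ge A_+$. If $A_-=A_+$, the same identity gives $\varpi(D)U=0$ for all such $\varpi$, and Proposition \ref{P:rigid} applies to $U$.

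Now let $A_->A_+$. Lemma \ref{L:mod}(c), with $\gamma=0$ and $J$ a left half-line, gives $d_j\lesssim|j|^{-9}$ as $j\to-\infty$. By the comparison used for \eqref{E:chain}, there is a standing wave $S$, of frequency $\omega$, with $\|U-S\|_j\lesssim|j|^{-7}$. It follows that $U-S=\cL(F(U)-F(S))$. Hence
\[
\Psi(t)=S(t)e^{-\sqrt\omega|x|}+i\int_{-\infty}^te^{i(t-t')\partial_x^2}\delta\,(F(U)-F(S))(t')\,dt'
\]
is a solution in $C(\R;L^2)$ with trace $U$. Its mass is conserved, as in the proof of Lemma \ref{L:avg}. It equals its limit at $-\infty$, which is $2A_-^{3-p}$. Lemma \ref{L:avg} now gives $|\int_IU|\lesssim|I|^{1-1/q-\sigma_c/2}=|I|^{3/4}$.

Suppose $A_+>0$. By the Duhamel formula, a weak limit of $\Psi(t_n+\cdot)$, with $t_n\to+\infty$, is a standing wave solution of amplitude $A_+$ plus a free $L^2$ wave. The free wave tends weakly to zero, so $2A_+^{3-p}\le2A_-^{3-p}$. This contradicts $A_->A_+$. Hence $A_+=0$.
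\end{proof}

\section{Profiles}\label{S:profiles}

Let $W_n$ be open intervals. We call a sequence of distributions $g_n$ on $W_n$ \emph{negligible} if $g_n=g_n^0+g_n^1$ on $W_n$, where $g_n^0$ is bounded in $H^{-1/q}(\R)$, has spectrum in $(-\infty,0]$, and
\[
\|\one_{W_n}g^0_n\|_{H^{-1/q}}+\|g_n^1\|_{L^2(W_n)}+\|\dot g_n^1\|_{L^1(W_n)}\to0 .
\]
A sequence $u_n\in L^q_\loc(\R)$ is \emph{admissible on $W_n$} if two conditions hold. First, there is $c>0$ such that $\|u_n\|_{L^q(I)}\le\eta$ whenever $|I|\le c$. Second, $\cD u_n=F(u_n)+g_n$ on $W_n$, with $g_n$ negligible.

A sequence of times $t_n$ is \emph{interior} if $\dist(t_n,W_n^c)\to\infty$. A \emph{profile at $t_n$} is a limit in $L^q_\loc$ of a subsequence of $u_n(t_n+\cdot)$. By Lemma \ref{L:compact}, profiles at interior times exist and are uniformly bounded entire solutions. So Proposition \ref{P:class} applies to them. We pass to subsequences freely, and we often omit the index $n$.

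For an admissible sequence,
\[
\gamma_j\le\gamma_j'+C\la\dist(j,W_n^c)\ra^{-20},\qquad\|\gamma'\|_{\ell^2}\to0 .
\]
Indeed, $\la D\ra^{-1/2}(\one_{W_n}g_n)\to0$ in $H^{1/2-1/q}$, and $\sum_j\|w\|_j^2\lesssim\|w\|_{H^{1/2-1/q}}^2$. The rest of $\cD u_n-F(u_n)$ is supported in $W_n^c$, and the kernel of $\la D\ra^{-1/2}$ is smooth and rapidly decaying away from $0$.

Suppose that the hypothesis of Lemma \ref{L:mod}(c) holds on $[a,b]\subset W_n$. Then
\begin{equation}\label{E:l3}
d_j\lesssim(K*\gamma')_j+\la j-a\ra^{-1/2}+\la b-j\ra^{-9}\quad\text{on }[a,b],\qquad\text{so}\quad\|d\|_{\ell^3[a,b]}\lesssim1 .
\end{equation}
Suppose in addition that $u_n=0$ on $(-\infty,0)$ and $a\ge1$. Then $\gamma_l$ decays rapidly as $l\to-\infty$. For $j\ge2a$, the middle term in \eqref{E:l3} may therefore be replaced by $aj^{-3/2}$, and
\begin{equation}\label{E:l2}
\|d\|_{\ell^2[2a,b]}\lesssim1 .
\end{equation}

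\begin{lemma}[change of amplitude]\label{L:drift}
Let $u_n$ be admissible and let $a_n\le b_n$ be interior. Suppose that all profiles at times in $[a_n,b_n]$ are standing waves, with amplitudes bounded below by a positive constant. Let the profiles at $a_n$ and $b_n$, along a common subsequence, have amplitudes $A$ and $B$. Then $A\ge B$.

Suppose moreover that $u_n=0$ on $(-\infty,0)$, that $a_n\to\infty$, that $a_n/2$ is interior, and that the hypothesis on the profiles holds on $[a_n/2,b_n]$. Then $A=B$.
\end{lemma}

\begin{proof}
Choose $\Omega_0$ to contain the frequencies of these profiles. For each fixed $R$ we have $d\to0$ uniformly on $[a_n-R,b_n+R]$. By \eqref{E:l3} and interpolation, $d\to0$ in $\ell^4$ on this interval. Since $R$ is arbitrary,
\begin{equation}\label{E:rho}
\|\rho\|_{\ell^2[a_n-R,b_n+R]}\to0\qquad\text{for every }R .
\end{equation}
Put $\bar\omega=\max\Omega$. Let $P$ be a real, smooth, compactly supported frequency cutoff, equal to $1$ for $|\tau|\le20\bar\omega$. Write $z=Pu_n$ and $y=u_n-z$. We apply Lemma \ref{L:Poh} to $z$ on $[a_n,b_n]$, with $L$ fixed. On $W_n$,
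\[
e=g_n+\big[F(z+y)-F(z)\big]-\cD y .
\]
Let $X_n=\|P_-(\chi z)\|_{\dot H^{3/4}}$. We claim that
\begin{equation}\label{E:claim}
\la e,\chi^2\dot z+\tfrac12\chi\chi'z\ra=o(1)(1+X_n).
\end{equation}

\emph{The terms with $y$.} Near $a_n$ and $b_n$ we have $y\to0$ in $L^q_\loc$. So their pairing with $\chi\chi'z$ tends to zero. By Lemma \ref{L:mod}(b), $\|y\|_j\lesssim\rho_j$. Since $F'(z)$ is symmetric, their pairing with $\chi^2\dot z$ equals
\[
\la y,\chi^2\partial_tF(z)\ra-\la y,\cD^*(\chi^2\dot z)\ra+O\Big(\sum_{a_n-L-1\le j\le b_n+L+1}\rho_j^2\Big).
\]
Let $\Pi$ be a real smooth multiplier, equal to $0$ for $|\tau|\le10\bar\omega$ and to $1$ for $|\tau|\ge15\bar\omega$. Since $\Pi y=y$, we may insert $\Pi$ on the right of both pairings. The commutators of $\Pi$ and $\cD^*\Pi$ with $\chi^2$ produce bounded functions that decay rapidly away from $a_n$ and $b_n$. They contribute $o(1)$. In view of \eqref{E:rho}, it remains to check that
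\[
\|\cD^*\Pi\dot z\|_j+\|\Pi\partial_tF(z)\|_j\lesssim\rho_j .
\]
For the first term this is Lemma \ref{L:mod}(b). For the second, expand $F(z)$ around $S_j$. The term $F(S_j)$ is annihilated by $\Pi$. The quadratic remainder and its time derivative contribute $O((k*d^2)_j)$, by \eqref{E:chain}. The linear term is a combination of $z-S_j$ and $S_j^2\,\overline{(z-S_j)}$. After we apply $\Pi$, it involves only the frequencies $|\tau|\ge8\bar\omega$ of $u_n$. So Lemma \ref{L:mod}(b) applies again.

\emph{The term with $g_n$.} The test function in \eqref{E:claim} differs from $\Phi=\partial_t(\chi z)$ by a function that is bounded in $H^1$ and supported in $W_n$. This difference contributes $o(1)$. Next, $|\la g^1_n,\Phi\ra|\lesssim\|\dot g^1_n\|_{L^1(W_n)}\to0$. Finally, by the condition on the spectrum,
\[
\la g_n^0,\Phi\ra=\la\one_{W_n}g_n^0,P_-\Phi\ra+\la\one_{W_n^c}g_n^0,P_-\Phi\ra .
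\]
Since $z$ has bounded spectrum, the high frequency part of $\chi z$ is a commutator, which is bounded in $H^2$. So $\|P_-\Phi\|_{H^{1/q}}\lesssim1+X_n$, and the first pairing is $o(1)(1+X_n)$. Outside $\supp\chi$, the function $P_-\Phi$ is a multiple of $\int(t-t')^{-2}(\chi z)(t')\,dt'$. Hence $\|P_-\Phi\|_{H^1(W_n^c)}\to0$, and the second pairing tends to zero. This proves \eqref{E:claim}.

It follows that $X_n$ is bounded, and that
\[
2X_n^2=c_p(A^{p+1}-B^{p+1})+O(L^{-1/2})+o(1).
\]
Letting $n\to\infty$ and then $L\to\infty$ gives $A\ge B$.

Under the additional hypotheses, \eqref{E:l2} and Lemma \ref{L:mod}(a) give $\limsup_n\|P_0(\chi z)\|_{L^2}\le C$, with $C$ independent of $L$. Let $\Pi_\mu$ be a smooth multiplier, equal to $1$ for $\tau\le-\mu$ and to $0$ for $\tau\ge-\mu/2$. For small $\mu$,
\[
X_n\lesssim\mu^{3/4}\|P_0(\chi z)\|_{L^2}+\|\chi\Pi_\mu z\|_{H^1}+\|[\Pi_\mu,\chi]z\|_{H^1}.
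\]
The second term tends to zero by Lemma \ref{L:mod}(b) and \eqref{E:rho}. The third is at most $C_\mu L^{-1/2}$. Let $n\to\infty$, then $L\to\infty$, then $\mu\to0$. We obtain $A=B$.
\end{proof}

\begin{proposition}[no creation of standing waves]\label{P:birth}
Let $u_n$ be admissible, and let $s_n$ and $t_n$ be interior, with $t_n-s_n\to\infty$. Suppose $u_n(t_n+\cdot)\to U\ne0$, and put $A=\lim_{t\to-\infty}|U(t)|>0$. Then every profile at $s_n$ is a standing wave of amplitude at least $A$.
\end{proposition}

\begin{proof}
Moving $t_n$ back by a slowly diverging amount, we may assume that $U$ is a standing wave. Fix $0<A'<A$. Let $\Sigma'$ be the set of standing waves whose amplitude lies between $A'$ and the uniform bound for the profiles. Fix a small $\eps>0$ and any $R>0$.

Suppose that, along a subsequence, there is a largest integer $j_n\in[s_n-R,t_n]$ at which $\min_{S\in\Sigma'}\|u_n-S\|_{j_n}>\eps$. A profile at a time in $[j_n,t_n]$ is either a translate of $U$, or stays $\eps$-close to $\Sigma'$ for all large positive times. By Proposition \ref{P:class}, it is a standing wave of amplitude at least $A'/2$. By Lemma \ref{L:drift}, the profile at $j_n$ has amplitude at least $A$. So it belongs to $\Sigma'$, which contradicts the choice of $j_n$.

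Since $\eps$, $R$ and $A'$ are arbitrary, Proposition \ref{P:class} gives the result.
\end{proof}

\begin{proposition}[no concentration]\label{P:conc}
Let $u_n$ be locally in $L^q$ on $(-\infty,T_n)$, with local time scales $\ell_n$. Suppose that
\[
\cD u_n=F(u_n)+g+g_n\quad\text{on }(\alpha_n,T_n),
\]
where $g_n$ is negligible and $g\in H^{-1/q}$ has spectrum in $(-\infty,0]$. Suppose that, for some $c>0$, we have $T_n>\alpha_n+c$ and $\ell_n\ge c$ on $(-\infty,\alpha_n+c]$. Then there is $c'>0$ such that, for large $n$,
\[
\ell_n(t)\ge c'\min(1,T_n-t)\qquad(t<T_n).
\]
\end{proposition}

\begin{proof}
If not, there are finite $T_n'<T_n$ such that the finite numbers
\[
\Lambda_n=\sup_{t<T'_n}\frac{\min(1,T_n'-t)}{\ell_n(t)}
\]
tend to infinity along a subsequence. Choose $t_n$ where the quotient is at least $\Lambda_n/2$. Put $\lambda_n=\ell_n(t_n)$ and $\beta_n=t_n+\frac12\min(1,T_n'-t_n)$. Then $\lambda_n\to0$, $(\beta_n-t_n)/\lambda_n\to\infty$, and $t_n>\alpha_n+c$ for large $n$. Moreover $\ell_n\ge\lambda_n/4$ on $(-\infty,\beta_n]$.

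Consider $\lambda_n^{1/q}(\one_{(-\infty,\beta_n)}u_n)(\lambda_nt)$. A forcing term $G$ is rescaled to $G_\lambda=\lambda^{1/q+1/2}G(\lambda t)$, and
\[
\|G_\lambda\|^2_{H^{-1/q}}=\frac1{2\pi}\int(\lambda^{-2}+\tau^2)^{-1/q}|\hat G|^2d\tau,\qquad
\|G_\lambda\|_{L^2}=\lambda^{\frac1q}\|G\|_{L^2},\qquad \|\dot G_\lambda\|_{L^1}=\lambda^{\frac1q+\frac12}\|\dot G\|_{L^1}.
\]
So $g+g_n$ becomes negligible, and the rescaled sequence is admissible on $(\alpha_n/\lambda_n,\beta_n/\lambda_n)$. A profile at $t_n/\lambda_n$ has norm $\eta$ in $L^q(-1,1)$. A profile at $(\alpha_n+c/2)/\lambda_n$ lies in $L^q(\R)$, so it is not a standing wave. This contradicts Proposition \ref{P:birth}.
\end{proof}

\begin{proposition}[persistence]\label{P:persist}
Let $\psi_n$ be global solutions that do not scatter, with data bounded in $\Hc$. Let $t_n\to\infty$, and assume that
\begin{equation}\label{E:H}
\|h_n\|_{L^q(t_n/4,\infty)}+\|\one_{(t_n/4,\infty)}\cD h_n\|_{\dot H^{-1/q}}+\sup_{T\ge t_n}\nu_T(\psi_n(0))\to0 .
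\end{equation}
Assume also that $\ell_n\ge c>0$ on $[t_n/16,t_n]$ and that $\ell_n(t_n)\le C$. Then, after passing to a subsequence, there is $\omega>0$ with the following property. For all $s_n\ge t_n$, the sequence $u_n(s_n+\cdot)$ is precompact in $L^q_\loc$, and its limits are standing waves of frequency $\omega$.
\end{proposition}

\begin{proof}
\emph{Step 1: admissibility.} Let $0\le\vartheta\le1$ be smooth, equal to $0$ for $t\le\frac1{16}$ and to $1$ for $t\ge\frac18$. Put $\tilde u_n=\vartheta(t/t_n)u_n$. On $W_n=(t_n/4,\infty)$ we have $\cD\tilde u_n=F(\tilde u_n)+\cD h_n+g_n^1$, where
\[
g_n^1(t)=c_0\int_{-\infty}^{t_n/8}(t-t')^{-3/2}\big(1-\vartheta(t'/t_n)\big)u_n(t')\,dt'.
\]
By Lemma \ref{L:avg}, $|\int_0^{t'}u_n|\lesssim|t'|^{1-1/q}$. An integration by parts gives $|g_n^1|+t|\dot g_n^1|\lesssim t^{-1/2-1/q}$ on $W_n$. So $\cD h_n+g_n^1$ is negligible. By Proposition \ref{P:conc}, the sequence $\tilde u_n$ is admissible on $W_n$.

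\emph{Step 2: no profile at times $b_n\ge t_n$ is decaying.} Suppose that $u_n(b_n+\cdot)\to U$, with $U$ decaying. By Proposition \ref{P:birth}, for a suitable $\Omega_0$ and a fixed $R$, the hypothesis of Lemma \ref{L:mod}(c) holds on $[b_n/3,b_n-R]$ for large $n$. By \eqref{E:l3} and Lemma \ref{L:mod}(a), $P_0\tilde u_n$ is bounded in $L^4(b_n/2,b_n)$. The function $(1-P_0)\tilde u_n$ has a uniformly bounded primitive. Hence
\[
\Big|\int_Iu_n\,dt\Big|\lesssim|I|^{3/4}\qquad\text{for }I\subset[b_n/2,b_n],\ |I|\ge1 .
\]
Choose $R_n\to\infty$ so slowly that $u_n(b_n+\cdot)-U\to0$ in $L^1\cap L^q(0,R_n)$, and put $b_n'=b_n+R_n$. Since $U$ is decaying, the last bound extends to $I\subset[b_n/2,b_n']$. Also $u_n(b_n'-\cdot)\to0$ in $L^q(0,r)$ for every $r$.

We check the hypothesis of Proposition \ref{P:restart} at $b_n'$. The averages $r^{-1}\int_{b_n'-r}^{b_n'}u_n$ tend to zero in $L^q_r(0,1)$ by Hardy's inequality. They tend to zero in $L^q_r(1,b_n'/3)$ by dominated convergence, because $r^{-1/4}\in L^q(1,\infty)$. The averages of $h_n$ tend to zero in $L^q_r(0,b_n'/3)$ by Hardy's inequality and \eqref{E:H}. For $r\ge b_n'/3$, Lemma \ref{L:avg} and \eqref{E:H} give
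\[
\Big|\int_{b_n'-r}^{b_n'}v_n\,dt\Big|=o(1)(b_n')^{1-1/q},
\]
which also contributes $o(1)$. So $\psi_n$ scatters for large $n$, a contradiction.

\emph{Step 3: the frequency is constant.} Since $\ell_n(t_n)\le C$, the profile at $t_n$ is not zero. By Step 2 it is a standing wave, of amplitude $A$ and frequency $\omega$. By Proposition \ref{P:birth}, all profiles at times in $[t_n/2,t_n]$ are standing waves of amplitude at least $A$.

Fix a small $\eps>0$. Suppose that, along a subsequence, there is a first integer $j_n\ge t_n$ with $\min_{S\in\Sigma_{\{\omega\}}}\|u_n-S\|_{j_n}>\eps$. By Step 2, all profiles at times in $[t_n,j_n]$ are standing waves of amplitude at least $A/2$. By the second part of Lemma \ref{L:drift}, the profile at $j_n$ has amplitude $A$. This contradicts the choice of $j_n$. Since $\eps$ is arbitrary, the proof is complete.
\end{proof}

\section{Non scattering solutions}\label{S:proofs}

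\begin{proof}[Proof of Theorem \ref{T:main}]
The three cases exclude each other, since $\psi(t)$ tends weakly to zero in case (S) but not in case (T).

If $T_+<\infty$, apply Proposition \ref{P:conc} to the constant sequence $u$, with $g=\cD h$. It gives $\ell(t)\gtrsim T_+-t$ near $T_+$, and Proposition \ref{P:typeI} gives (B).

Now assume that $T_+=\infty$ and that (S) fails. We prove (T).

\emph{Step 1: convergence of the trace.} The function $\ell$ is finite, positive and continuous. By Proposition \ref{P:typeI}, the quotient $t/\ell(t)$ is unbounded. So there are $\bar t_n\to\infty$ such that
\[
t_n:=\frac{\bar t_n}{\ell(\bar t_n)}=\max_{0\le t\le\bar t_n}\frac t{\ell(t)}\to\infty .
\]
Put $\lambda_n=\ell(\bar t_n)$, and rescale the solution so that its trace is $u_n=\lambda_n^{1/q}u(\lambda_nt)$. Then $\ell_n(t_n)=1$, and $\ell_n(t)\ge t/t_n$ on $[0,t_n]$. The quantities in \eqref{E:H} are scale invariant, and they tend to zero because $\bar t_n\to\infty$. So Proposition \ref{P:persist} applies.

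The local time scale of a standing wave is a constant determined by its frequency. It follows that
\[
\sup_{t\ge\bar t_n}|\ell(t)/\lambda_n-1|\to0 .
\]
Hence $\lambda_n$ has a finite positive limit. Scaling back, we find $\omega>0$ such that $\min_{S\in\Sigma_{\{\omega\}}}\|u-S\|_j\to0$ as $j\to+\infty$.

\emph{Step 2: square summability.} Let $u^+=\one_+u$, $h^+=\one_+h$ and $f=F(u^+)$. On all of $\R$,
\[
\cD u^+=f+\cD h^+,\qquad h^+\in\dot H^{1/2-1/q}.
\]
Thus the sequence $\gamma$ associated with $u^+$ is in $\ell^2(\Z)$. Take $\Omega_0=\{\omega\}$. Lemma \ref{L:mod}(c) on a right half-line gives $\sum_{j\ge0}d_j^2<\infty$.

\emph{Step 3: the decomposition.} Let $\varpi\in C_c^\infty(0,\infty)$ equal $1$ on $\Omega$. Put $f_1=\varpi(D)f$ and $f_2=f-f_1$. We claim that $f_2\in\dot H^{-1/q}$. Let $P$ be a smooth compactly supported frequency cutoff, equal to $1$ on a neighborhood of $\{0\}\cup\supp\varpi$. By Lemma \ref{L:mod}(a), $(P-\varpi(D))u^+\in L^2(\R)$. This function has bounded spectrum, so
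\[
(P-\varpi(D))f=\cD(P-\varpi(D))(u^+-h^+)\in\dot H^{-1/q}.
\]
Next, $(1-P)F(S_j)=0$. By \eqref{E:chain}, the norms $\|(1-P)f\|_{L^{\tilde q}(j-1,j+1)}$ are $O((k*d)_j)$ for $j\ge0$, and they decay rapidly as $j\to-\infty$. Hence $(1-P)f\in H^{-1/q}$. Its spectrum avoids a neighborhood of $0$, so the claim follows.

In \eqref{E:Duhamel} we may integrate $f=f_1+f_2$ from $-\infty$, where $f_1$ decays rapidly. As $t\to\infty$, we have $\one_{(-\infty,t)}f_2\to f_2$ in $\dot H^{-1/q}$. By \eqref{E:linear}, the data and $f_2$ together contribute $e^{it\partial_x^2}\psi^++o(1)$ in $\Hc$, where
\[
\psi^+=\psi_0+i\int_\R e^{-it\partial_x^2}\delta f_2(t)\,dt .
\]
Since $f_1$ has spectrum in $(0,\infty)$, its contribution is
\[
(D-\partial_x^2)^{-1}(\delta f_1)=\varpi(D)\frac{e^{-|x|\sqrt D}}{2\sqrt D}\,f .
\]
The kernel of this multiplier is a Schwartz function of $t$ with values in $H^1_x$. Let $j$ be the integer part of $t$, and let $\omega_j$ be the frequency of $S_j$. Replacing $f$ by $F(S_j)$ makes an error $O((k*d)_j)=o(1)$ in $H^1_x$, and yields $S_j(t)e^{-\sqrt{\omega_j}|x|}$. Since $\omega_j\to\omega$, this proves (T).
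\end{proof}

For the second theorem we need stability under perturbations that are large but have already left the origin.

\begin{lemma}\label{L:stable}
Let $\psi_0,\phi\in\Hc$, $\theta_n\in\R$ and $\tau_n\to+\infty$. Suppose that
\[
\psi_{0,n}=\psi_0+e^{i\theta_n}e^{i\tau_n\partial_x^2}\phi+o(1)\quad\text{in }\Hc .
\]
Then $T_+(\psi_{0,n})\to T_+(\psi_0)$. If $\psi_0\in\cS$, then $\psi_{0,n}\in\cS$ for large $n$.
\end{lemma}

\begin{proof}
We have $h_n\to h$ in $L^q(0,\infty)$. So (L2) gives the last assertion and the lower bound for the lifespans. Suppose that $T_+(\psi_0)<T<T_+(\psi_{0,n})$ along a subsequence. The sequence $\cD(h_n-h)$ is negligible on $(0,T)$. The functions $|u_n|^q$ are uniformly integrable on $(-\infty,T_+(\psi_0)/2)$. By Proposition \ref{P:conc} with $g=\cD h$, the sequence $u_n$ is bounded in $L^q(0,T_+(\psi_0))$. By (L2), $u$ belongs to this space. This contradicts (L1).
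\end{proof}

\begin{proof}[Proof of Theorem \ref{T:boundary}]
By Lemma \ref{L:stable} with $\phi=0$, the function $T_+$ is continuous and the sets $\cS$ and $\cB$ are open. So $\cT$ is closed and contains both boundaries.

Let $\psi_0\in\cT$. By scaling we may assume $\omega=1$. Take $\tau_n\to\infty$ and put
\[
\Psi_n=e^{-i\theta(\tau_n)}\psi(\tau_n)=\varphi_0+e^{-i\theta(\tau_n)}e^{i\tau_n\partial_x^2}\psi^++o(1).
\]
Where it is positive, the function $s\mapsto M(s\varphi_0)^{(1-\sigma_c)/\sigma_c}E(s\varphi_0)$, $s>0$, has its unique maximum at $s=1$. Theorem \ref{T:known} and Lemma \ref{L:stable} therefore show that, for fixed $0<\eps_0<1$ and large $n$,
\begin{equation}\label{E:ends}
\Psi_n-\eps_0\varphi_0\in\cS,\qquad\Psi_n+\eps_0\varphi_0\in\cB .
\end{equation}

\emph{Claim.} There is $\eps_0\in(0,1)$ such that, for all large $n$ and all $\|\phi\|_{\Hc}\le\eps_0$, the segment $\{\Psi_n+\phi+\eps\varphi_0:\ -\eps_0\le\eps\le\eps_0\}$ contains at most one point of $\cT$.

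Assume the claim, and fix $n$ large. For small $\phi$, the endpoints of the segment lie in $\cS$ and $\cB$, by \eqref{E:ends}. By connectedness the segment meets $\cT$ exactly once, with $\cS$ on one side and $\cB$ on the other. The crossing point depends continuously on $\phi$, because $\cT$ is closed. So near $\Psi_n$ the set $\cT$ is a continuous graph over a real hyperplane, and it separates $\cS$ from $\cB$. By (L2) and time reversal, the flow for time $\tau_n$, followed by the phase rotation, is a homeomorphism between neighborhoods of $\psi_0$ and $\Psi_n$. It preserves the three sets. This proves the theorem.

\emph{Proof of the claim.} If it fails, then along a subsequence there are $\phi_n\to0$ and real numbers $0\ne\eps_n\to0$ such that $\Psi_n+\phi_n$ and $\Psi_n+\phi_n+\eps_n\varphi_0$ both lie in $\cT$. Let $u_n$ and $u_n'$ be their traces. By (L2), both converge in $L^q_\loc([0,\infty))$ to $S=Ae^{it}$, where $A^{p-1}=2$. Apply Proposition \ref{P:persist} with $t_n\to\infty$ slowly. It shows that both sequences are bounded in the norms $\|\cdot\|_j$, uniformly in $j\ge0$. It also shows that all their limits at times tending to infinity are standing waves of frequency $1$.

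Let $h_*=\one_+[e^{it\partial_x^2}\varphi_0](0)$ and $w_n=\one_+(u_n'-u_n)$. Then
\begin{equation}\label{E:diff}
w_n=\eps_nh_*+\cL(B_nw_n),\qquad B_n=\int_0^1F'(u_n+sw_n)\,ds .
\end{equation}
In particular $|\eps_n|\lesssim\|w_n\|_0$.

The matrix $\mathbf M$ in \eqref{E:M} is holomorphic for $\Im\tau<0$. There the relation $4\tau^2=\varsigma^2(4-\varsigma^2)$ shows that $\det\mathbf M$ can vanish only at
\[
\tau=-i\lambda_0,\qquad\lambda_0=\tfrac12(p-1)\sqrt{(p-1)^2-4}>0 .
\]
At this point $\varsigma=2\Re\sqrt{1+i\lambda_0}=p-1$. Fix $0<\kappa<\lambda_0$. Let $j_n\ge0$ maximize $e^{-\kappa j}\|w_n\|_j$, and put $\tilde w_n=w_n(j_n+\cdot)/\|w_n\|_{j_n}$. Then
\[
\|\tilde w_n\|_0=1,\qquad\|\tilde w_n\|_j\le e^{\kappa j},\qquad |\eps_n|/\|w_n\|_{j_n}\lesssim e^{-\kappa j_n}.
\]
We may assume that $j_n$ is constant or tends to infinity. In the second case, the limits of $u_n$ and $u_n'$ at $j_n$ are standing waves of frequency $1$ whose difference decays at $-\infty$. So they coincide. In both cases $B_n(j_n+\cdot)$ converges in $L^2_\loc$, on the relevant range of times, to $F'(S')$ for a standing wave $S'$ of frequency $1$. On bounded intervals, $\cL$ is compact on $L^q$. The distant past is controlled by the weight $e^{\kappa j}$. So \eqref{E:diff} shows that a subsequence of $\tilde w_n$ converges in $L^q_\loc$ to a nonzero limit.

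Suppose $j_n\to\infty$. The limit $w$ solves $\cD w=F'(S')w$ on $\R$, with $\|w\|_j\le e^{\kappa j}$. The real and imaginary parts of $e^{-\kappa t}w/S'$ form a vector annihilated by $\mathbf M(D-i\kappa)$. This symbol has a smooth inverse of order $-\frac12$. Hence $w=0$, a contradiction.

Suppose $j_n$ is constant. Undoing the translation, we obtain $w\ne0$, supported in $t\ge0$, with $\|w\|_j\lesssim e^{\kappa j}$ and
\[
w=ch_*+\cL(F'(S)w)\qquad\text{for some }c\in\R .
\]
We have $\one_+S=h_*+\cL(\one_+F(S))$ and $F'(S)S=pF(S)$. So $w'=w-c\one_+S$ solves
\[
\cD w'=F'(S)w'+c(p-1)\one_+F(S).
\]
By \eqref{E:M}, the Fourier--Laplace transform of $\Re(e^{-it}w')$ equals
\[
\frac{c(p-1)A}{i\tau\,(\varsigma(\tau)+1-p)} .
\]
It is holomorphic for $\Im\tau<-\kappa$, while the denominator vanishes at $-i\lambda_0$. Hence $c=0$. Then $w$ solves a homogeneous Volterra equation, so $w=0$. This contradiction proves the claim.
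\end{proof}

\end{document}
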